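\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hc}{\mathbf{H}^2_{\mathbb{C}}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title[Virtual spherical CR-structures]{Every closed hyperbolic 3-manifold virtually admits a spherical CR-structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Complex hyperbolic geometry, Spherical CR-structures, Hyperbolic 3-manifolds, Finite covers.}
\subjclass[2020]{57M50, 57K32, 32V05, 57R42.}

\begin{abstract}
We show that there is an integer $k$ such that every closed oriented 3-manifold whose fundamental group surjects onto the free group of rank $k$ admits a spherical CR-structure. In particular, every closed hyperbolic 3-manifold has a finite cover with such a structure.

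It follows that a closed 3-manifold is finitely covered by a spherical CR-manifold if and only if it has neither Euclidean nor $Sol^3$-geometry. So the obstruction found by Goldman in 1983 is the only one that persists in all finite covers.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
The group $G=\mathbf{PU}(2,1)$ acts on the sphere $S^3=\partial\hc$. A \emph{spherical CR-structure} on a 3-manifold is an atlas with values in $S^3$ and transition maps in $G$. It is \emph{uniformizable} if the manifold is the quotient of the domain of discontinuity of a discrete subgroup of $G$. The basic problem of the subject is to decide which 3-manifolds carry such structures.

The examples of Burns and Shnider \cite{BS} include $S^1\times S^2$ and the compact quotients of the Heisenberg group. Many circle bundles over surfaces were added later \cite{GKL,AG}. In the other direction there is the following result.

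\begin{thm}[Goldman \cite{Go83}]\label{thm:goldman}
A closed 3-manifold with Euclidean or $Sol^3$-geometry has no spherical CR-structure.
\end{thm}

Most of the recent work concerns hyperbolic 3-manifolds.

\begin{thm}[Schwartz \cite{Sch03,Sch07}]
There are closed hyperbolic 3-manifolds with uniformizable spherical CR-structures. They include infinitely many Dehn fillings of the Whitehead link complement.
\end{thm}

\begin{thm}[Deraux and Falbel \cite{DF}, Ma and Xie \cite{MX}]
The figure-eight knot complement, the magic manifold $6^3_1$ and the manifold $m295$ admit uniformizable spherical CR-structures.
\end{thm}

See \cite{PW,Ac,MX26,QA} for further examples. In each of these works one starts from an explicit discrete group, usually a complex hyperbolic triangle group, and identifies the manifold at the end. This does not tell us whether a hyperbolic manifold given in advance, or any of its finite covers, has a spherical CR-structure. Constructions that start from a triangulation, such as \cite{Fa}, in general give branched structures.

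\subsection{Our result}
We prove an existence theorem whose only hypothesis is on the fundamental group. Let $F_k$ be the free group of rank $k$.

\begin{thm}\label{thm:main}
There is an integer $k$ with the following property. If $M$ is a closed oriented 3-manifold and $\pi_1(M)$ surjects onto $F_k$, then $M$ admits a spherical CR-structure compatible with its orientation.
\end{thm}

Together with the work of Agol \cite{Agol}, this solves the existence problem up to finite covers.

\begin{thm}\label{thm:virtual}
A closed 3-manifold has a finite cover with a spherical CR-structure if and only if it has neither Euclidean nor $Sol^3$-geometry. In particular, every closed hyperbolic 3-manifold has such a cover.
\end{thm}

The proof of Theorem \ref{thm:main} is organized around immersed annuli in $S^3$ with standard ends, which we call rings.
\begin{itemize}
\item For any finite set of rings we find a surface $\Sigma$ such that every closed chain of these rings bounds a spherical CR-structure on $\Sigma\times S^1$.
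\item We show that, under a finiteness condition on the boundary values, a compact 3-manifold can be immersed in $S^3$ so that a given annulus in its boundary becomes a chain of rings. The rings come from a finite set that does not depend on the manifold.
\item These two steps would give manifolds containing $\Sigma\times S^1$. To remove this restriction we drill thin tunnels in $\Sigma\times S^1$ until it is a handlebody $Z$. We embed $Z$ in $M$ and apply the second step to the complement.
\end{itemize}
The last step looks circular, because the tunnels depend on $\Sigma$ and contribute to the boundary values. However, after moving it by an element of $G$, each short piece of a tunnel is close to one standard model. These elements of $G$ become holonomy, and this is where the free quotient is used.

The closest earlier results that we know are in conformal geometry. Kapovich \cite{Ka93} constructed flat conformal structures on finite covers of graph manifolds. Hwang showed that every closed oriented 3-manifold is a connected summand of a conformally flat one, see \cite{Ka04}. Several of our tools are adapted from other settings: the necklaces of Gromov, Lawson and Thurston \cite{GLT}, the mixing of real and complex Fuchsian pieces \cite{GKL}, bubbling of branched structures \cite{GKM}, the Montesinos move \cite{Mon}, and triangulations of bounded degree \cite{CT}.

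\subsection{Two remaining questions}
We do not compute $k$, and we do not claim that our structures are uniformizable.

\begin{ques}
Does Theorem \ref{thm:main} hold with $k=2$? Does every closed hyperbolic 3-manifold have a finite cover with a uniformizable spherical CR-structure?
\end{ques}

\textbf{Outline of the paper}: Section \ref{sec:background} collects the facts we use. In Section \ref{sec:rings} we introduce rings and fill them by branched solid tori. In Section \ref{sec:product} we remove the branching and obtain the structures on $\Sigma\times S^1$. Section \ref{sec:uniform} contains the immersion theorem. Theorems \ref{thm:main} and \ref{thm:virtual} are proved in Section \ref{sec:proof}.

\section{Background}\label{sec:background}
We refer to \cite{Go} for complex hyperbolic geometry. From now on a CR-structure means a spherical CR-structure.

\subsection{Immersions and gluing}
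An \emph{immersion} of an oriented 3-manifold is a locally injective, orientation-preserving map to $S^3$. It pulls back the CR-structure of $S^3$. Suppose that two CR-manifolds are glued along boundary surfaces on which their charts agree up to elements of $G$, and that they lie on opposite sides of these surfaces. Then the union is a CR-manifold. We only keep track of homeomorphism types, which is enough in dimension three \cite{Moi}.

Let $\mathcal F\simeq S^3\times SO(3)$ be the bundle of oriented frames of $S^3$. Then $\pi_1(\mathcal F)=\Z/2$ and $\pi_2(\mathcal F)=0$. A \emph{formal immersion} of $V$ is a bundle map $TV\to TS^3$ that is an orientation-preserving isomorphism on each fiber. It induces a spin structure on $V$, and so does an immersion of an oriented surface on that surface. The double cover of $\mathcal F$ is 2-connected. Therefore a formal immersion given near a subcomplex of $V$ extends over $V$ whenever its spin structure does, and every extension of the spin structure is realized.

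\begin{thm}\label{thm:h}
Let $V$ be a compact connected oriented 3-manifold and $C\subset V$ a subcomplex. Let $\varphi$ be a formal immersion of $V$ which is the differential of a smooth immersion near $C$.
\begin{enumerate}
\item {\rm(Hirsch \cite{Hi})} If $V$ is obtained from a neighborhood of $C$ by attaching handles of index at most two, then $\varphi$ is homotopic relative to $C$ to the differential of an immersion.
\item {\rm(Eliashberg and Mishachev \cite{EM})} If $C=\partial V$, the given immersion extends to a smooth map $f:V\to S^3$ which is an immersion outside finitely many disjoint interior balls. For each of these balls $B$ there are coordinates near $B$ and near $f(B)$ in which $B$ is the unit ball of $\R^2\times\R$ and $f(y,s)=(y,\,s^3+3(|y|^2-1)s)$.
\end{enumerate}
\end{thm}

Let $S\subset V$ be a properly embedded two-sided surface. A map is \emph{folded along $S$} if it is a local diffeomorphism off $S$ and has the local form $(y,s)\mapsto(y,s^2)$ along $S$. Let $T(V,S)$ be the bundle obtained by cutting $TV$ along $S$ and regluing it with the normal direction reversed. A folded map determines a fiberwise isomorphism $T(V,S)\to TS^3$, up to homotopy.

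\begin{thm}[Eliashberg \cite{El}, see also {\cite[2.1.3]{Gr}}]\label{thm:fold}
Let $V$ be compact and connected and let $S$ be nonempty. Let $f$ be a map to $S^3$ defined near $\partial V$ and folded along $S$. If the associated fiberwise isomorphism extends over $T(V,S)$, then $f$ extends to a map on $V$ which is folded along $S$.
\end{thm}

\subsection{Circle bundles}\label{sub:bundles}
Consider an oriented 3-manifold which is a circle bundle over a compact connected orientable surface, with a section given over the boundary. It has an Euler number $e$, which is additive under gluing. The section extends, and the bundle is a product, if $e=0$. If $3$ divides $e$, there is a fiberwise 3-fold cover to which the section lifts, and its Euler number is $e/3$. We use two standard bundles, whose Euler numbers have opposite signs \cite{GKL}.

Regard $S^3$ as the unit sphere of $\C^2$. The map $(z_1,z_2)\mapsto z_1$ makes $S^3\setminus\{z_2=0\}$ a circle bundle over the unit disk. Its quotient by a Fuchsian surface group of genus $p$, lifted to $\mathbf{SU}(1,1)$, has Euler number $1-p$. Put $D_r=\{|z|\le r\}$. We fix $r_0>0$ such that for every $p\geq2$ the disk $D_{r_0}$ embeds in one of these surfaces of genus $p$. Cyclic covers of a surface of genus two will do.

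Next let $P$ be a Lagrangian plane. The orthogonal projection $\Pi:S^3\setminus\partial P\to P$ is the unit normal bundle of $P$. The complex structure identifies the normal bundle with the tangent bundle, reversing orientation. So over a compact surface $S$ modeled on $P$, the Euler number relative to the section tangent to $\partial S$ is $-\chi(S)$.

\subsection{The standard tube}\label{sub:tube}
We also use Heisenberg coordinates $[z,t]$ on $S^3$ minus a point. Let $T_u=\exp(u\mathbf x)$ be the left translation by $[u,0]$ for $u\in\R$, and put $T=T_1$. Let $\delta_\lambda[z,t]=[\lambda z,\lambda^2t]$.

Let $P$ be the Lagrangian plane bounded by the real axis. We identify it with the upper half-plane, so that $T_u$ acts by $w\mapsto w+u$. The union of the real axis and $\Pi^{-1}\{\operatorname{Im}w\le1\}$ is a solid tube $\T$, invariant under all $T_u$. The fibers of $\Pi$ in $\partial\T$ are meridians. The tube meets the plane $\operatorname{Re}z=0$ in a closed disk $\Delta$. We write $\T_J=\bigcup_{u\in J}T_u\Delta$, and $\T'_J$ for the larger tube with cross-section $\delta_2\Delta$.

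\section{Rings and branched solid tori}\label{sec:rings}

\subsection{Rings}
For $|z|<1$ and $t\in\R$ put
$$\theta(z,t)=\bigl(z,\sqrt{1-|z|^2}\,e^{2\pi it}\bigr)\in S^3,$$
and orient the domain so that $\theta$ is an immersion. Let $A=S^1\times[0,1]$ and $\theta_r(\zeta,t)=\theta(r\zeta,t)$. An immersion of $A$ has an inner and an outer side, named so that $|z|<r$ is the inner side of $\theta_r$. Its two partial derivatives and its normal give a \emph{frame map} $A\to\mathcal F$.

The image of $\theta_r$ is a standard torus. Along either coordinate circle the frame makes one full turn, so both circles give the nontrivial element of $\pi_1(\mathcal F)$.

\begin{defn}
A \emph{ring} of radius $r\le r_0$ is a smooth immersion $R:A\to S^3$ which equals $\theta_r$ near $\partial A$, and whose frame map is homotopic relative to $\partial A$ to that of $\theta_r$.

Let $R$ and $R'$ be rings of radii $r<r'$. A \emph{shell} from $R$ to $R'$ is an immersion of $\{r\le|z|\le r'\}\times[0,1]$ which equals $\theta$ near $t=0,1$ and restricts to $R$ and $R'$ on the two sides. We write $R\prec R'$ if there is such a shell.
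\end{defn}

The relation $\prec$ is transitive. Rings of the same radius can be concatenated.

\begin{lem}\label{lem:lower}
For any rings $R_1,\dots,R_n$ there is a ring $R$ with $R\prec R_i$ for all $i$.
\end{lem}

\begin{proof}
By transitivity we may take $n=2$. Let $V=A\times[-1,1]$ and $S=A\times\{0\}$. Choose a positive function $\varrho$ on $[-1,1]$ whose values at $-1$ and $1$ are the two radii, and whose only critical point is a nondegenerate minimum at $0$. Near $\partial A\times[-1,1]$ define
$$f(\zeta,t,s)=\theta(\varrho(s)\zeta,t).$$
Near $s=-1$ and $s=1$ let $f$ be a thin collar on the inner side of $R_1$ and of $R_2$.

The bundle $T(V,S)$ is $TA\oplus\R$, so a fiberwise isomorphism to $TS^3$ amounts to a map $V\to\mathcal F$. Such a map extending the boundary values exists, since both frame maps are homotopic to the standard one. By Theorem \ref{thm:fold}, $f$ extends to a map folded along $S$. Then $R=f|_S$ is a smooth immersion, and the slices $s=\mathrm{const}$ deform it to $R_1$, so it is a ring. The restrictions of $f$ to the two halves of $V$ are the required shells.
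\end{proof}

\subsection{A filling with one branch curve}
A map from a 3-manifold to $S^3$ is \emph{branched along a link} if it is an immersion off the link, and near each point of the link it is a 3-fold cyclic cover of a ball branched over a smooth diameter.

A ring $R$ closes up to an immersion $\bar R$ of $S^1\times\R/\Z$. Put $c=S^1\times\{0\}$ and $h=\{1\}\times\R/\Z$. Let $Y$ be the solid torus with this boundary in which $h$ is a meridian.

\begin{prop}\label{prop:branched}
The map $\bar R$ extends to a map $f:Y\to S^3$ which is branched along a core of $Y$, with $Y$ on the inner side of $\bar R$.
\end{prop}

\begin{proof}
On a small neighborhood of a core $U$ define
$$f(\zeta,w)=\bigl(\sqrt{1-|w|^6}\,\zeta,\,w^3\bigr),$$
replacing $w$ by $\bar w$ if the orientation requires it. Along the boundary of this neighborhood, the frames over $c$ and $h$ both give the nontrivial element of $\pi_1(\mathcal F)$, because $3$ is odd. The same is true for $\bar R$. As $\pi_2(\mathcal F)=0$, the two frame maps are homotopic. So Theorem \ref{thm:h}(2) extends $f$ over $Y$.

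On each of the exceptional balls $B$ the map $f$ is an orientation-reversing embedding. Remove $B$ and glue in the ball $\overline{S^3\setminus f(B)}$ by means of $f$. The new map is an immersion along the two open hemispheres of $\partial B$, and has local degree two around the equator. Now cut along the upper hemisphere and insert a copy of $S^3$ slit along its image, which is again a ball. This raises the local degree to three. The domain is still homeomorphic to $Y$. The map is now branched along $U$ and along circles $E_1,\dots,E_n$, which bound disjoint disks in $Y\setminus U$.

To absorb the $E_j$ we use a local move. On a large disk $D\subset\C$ put
$$\phi(z)=z^5+\eta(|z|)\left(5z-\tfrac{10}3z^3\right),$$
where $\eta$ equals $1$ on a large interval and then decreases slowly to $0$. Where $\eta=1$ we have $\phi'=5(z^2-1)^2$. So $\phi$ is a branched cover of degree five whose only singular points are $\pm1$, both of local degree three. Since $\phi$ is odd, the maps
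$$\phi_t(z)=e^{5\pi it}\phi(e^{-\pi it}z)$$
satisfy $\phi_0=\phi_1=\phi$, and they all agree near $\partial D$. Hence on $D\times[0,1]$ we may replace $(\phi(z),t)$ by $(\phi_t(z),t)$, with $t$ reparametrized to be stationary near the ends. This inserts a half twist between the two singular strands. On the singular link it is a band surgery along the segment $[-1,1]$.

Join $U$ to the circles $E_j$ by disjoint arcs whose interiors miss $U$ and the spanning disks. By general position $f$ is injective on each arc. Thicken the $j$-th arc to a narrow strip $\Delta_j$ on which $f$ is injective. We let the strip stop just short of $U$ and $E_j$, with its ends parallel to them. Cut $Y$ along $\Delta_j$ and insert, cyclically, two copies of $S^3$ slit along $f(\Delta_j)$. This does not change the topology of $Y$, and it adds the branch curve $\partial\Delta_j$.

Near either end of $\Delta_j$ the map is now the product of an interval and a 5-fold branched cover of a disk. The monodromy of this cover consists of two 3-cycles with one common letter. All such pairs are conjugate, so the cover is equivalent to $\phi$, with $[-1,1]$ corresponding to the remaining piece of the arc. Apply the move at both ends of every strip.

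For each $j$, the two bands, the strip and the disk spanning $E_j$ form an embedded disk which meets $U$ in an arc of its boundary. These disks are disjoint, and the new singular set is obtained by sliding $U$ across them. So it is a core of $Y$.
\end{proof}

\section{CR-structures on products}\label{sec:product}
The main result of this section is Theorem \ref{thm:product}.

\subsection{Thin tubes along Legendrian curves}
Fix a norm on the Lie algebra of $G$. A sequence $(g_j)$ in $G$ is \emph{$\varepsilon$-straight} if
$$g_j^{-1}g_{j+1}=\exp(\xi_j)T,\qquad\|\xi_j\|\le\varepsilon.$$
Fix a smooth function $\beta:\T_{[0,1]}\to[0,1]$ which is $0$ near $u=0$ and $1$ near $u=1$. The \emph{tube map} of the sequence is the smooth map $d$ given by
\begin{equation}\label{eq:tube}
d(T^jx)=g_j\exp\bigl(\beta(x)\xi_j\bigr)x,\qquad x\in\T_{[0,1]}.
\end{equation}
In the next lemma, maps to $S^3$ are regarded as maps to the manifold by developing along $\gamma$.

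\begin{lem}\label{lem:tube}
For every $\varepsilon>0$ there is $L$ such that the following statements hold in any CR-manifold.
\begin{enumerate}
\item Let $\gamma$ be a Legendrian knot with trivial holonomy. For all large $m$ there is an $\varepsilon$-straight sequence of period $m$ whose tube map embeds $\T/\langle T^m\rangle$ as a tubular neighborhood of $\gamma$. The resulting framing of $\gamma$ does not depend on $m$.
\item Let $\gamma$ be an embedded Legendrian arc. Suppose it begins and ends with the axes of disjoint embedded tubes $b\T'_{[0,L]}$ and $b'\T'_{[-L,0]}$, where $b,b'\in G$, and does not meet them elsewhere. Then there is an $\varepsilon$-straight sequence $g_0=b,\dots,g_m=b'$ whose tube map embeds $\T_{[0,m]}$ as a tubular neighborhood of $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $G$ acts transitively on nonzero vectors of the contact planes, with contractible stabilizers. So there is a smooth path $a(t)\in G$ taking the value of the vector field $\mathbf x$ at the origin to $\gamma'(t)$. In (1) we take $t\in\R/\Z$. In (2) we take $a(t)=bT_t$ on the first straight segment, and similarly on the last. Then $a^{-1}a'=\mathbf x+\mathbf p(t)$, where $\mathbf p(t)$ lies in the Lie algebra of the stabilizer of the origin and vanishes on the straight segments.

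Given a function $0<\lambda(t)\le1$, define a parameter $u$ by $dt=\lambda\,du$, and put $g(u)=a(t)\delta_{\lambda(t)}$. If $\mathbf d$ generates the dilations, then
$$g^{-1}\frac{dg}{du}=\mathbf x+\lambda\operatorname{Ad}(\delta_\lambda^{-1})\mathbf p(t)+\lambda'(t)\,\mathbf d.$$
On the Lie algebra of the stabilizer, $\operatorname{Ad}(\delta_\lambda^{-1})$ has eigenvalues $1,\lambda,\lambda^2$. So the middle term is $O(\lambda)$.

In (1) take $\lambda=1/m$. In (2) take $\lambda=1$ near the two endpoints. Let it decrease inside the straight segments, with $|\lambda'|\le2/L$, to a very small constant, chosen so that $u$ ranges over an interval $[0,m]$ with $m\in\Z$. In both cases $g^{-1}dg/du$ is as close to $\mathbf x$ as we wish, and in (2) the required $L$ does not depend on $\gamma$. Put $g_j=g(j)$.

The plane $\operatorname{Re}z=0$ is transverse to the real axis and invariant under dilations. So if the constant value of $\lambda$ is small, the map $\Phi(T_up)=g(u)p$, for $p\in\delta_2\Delta$, parametrizes a tubular neighborhood of $\gamma$. Its framing is determined by $a$. The maps $g_j^{-1}\Phi T^j$ and $g_j^{-1}dT^j$ are both $C^1$-close to the inclusion of $\T_{[0,1]}$, uniformly in $j$. Thus $\Phi^{-1}d$ is uniformly $C^1$-close to the identity, and the lemma follows.
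\end{proof}

\subsection{Necklaces}
We now fill a thin tube by a circle bundle whose fiber is the meridian.

\begin{prop}\label{prop:necklace}
Let $\gamma$ be a Legendrian knot with trivial holonomy in a CR-manifold, and let $\ell$ be a longitude. There is an integer $e_0$ with the following property. For all large $N$ there are a tubular neighborhood $\nu$ of $\gamma$ and a CR-manifold $C_N$ such that:
\begin{enumerate}
\item $C_N$ is a circle bundle over a compact connected orientable surface with four boundary circles;
\item near each boundary torus, $C_N$ is isomorphic to a neighborhood of $\partial\nu$ in $\nu$, with fibers corresponding to meridians;
\item the Euler number of $C_N$ relative to the four copies of $\ell$ is $2N+e_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sigma_j$ be the complex involution in the $\C$-circle with center $[j+\frac12,0]$ and radius $1/\sqrt2$. It preserves $P$, and acts there as the reflection in the semicircle with the same center and radius. Consecutive semicircles are orthogonal and the others are disjoint. So the $\sigma_j$ generate a right-angled reflection group $W$.

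Let $\mathcal Q\subset P$ be the region above the semicircles and below the line $\operatorname{Im}w=1$. Let $W_0$ be the kernel of the map $W\to(\Z/2)^2$ sending the even and the odd generators to the two basis vectors. Define
$$C_N=\Pi^{-1}(W\mathcal Q)/\langle W_0,T^{2N}\rangle.$$
Its base consists of four copies of the annulus $\mathcal Q/\langle T^{2N}\rangle$, which has $2N$ right-angled corners. Hence the base has Euler characteristic $-2N$. By Subsection \ref{sub:bundles}, the Euler number relative to an orbit of $T_u$ in $\partial\T$ and its images under $W$ is $2N$.

We deform the CR-structure of $C_N$. Take $(g_j)$ from Lemma \ref{lem:tube}(1) with $m=2N$ and $\varepsilon$ small. For even $j$ put $s_j=g_j\sigma_0g_j^{-1}$. For odd $j$ let $s_j$ be the complex involution whose polar vector is orthogonal to those of $s_{j-1}$ and $s_{j+1}$. Consecutive $s_j$ commute, so $\rho(\sigma_j)=s_j$ defines a representation of $W$.

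The pair $g_j^{-1}(s_{j-1},s_j)g_j$ tends to $(\sigma_{-1},\sigma_0)$ as $\varepsilon\to0$, uniformly in $j$. The group $G$ is transitive on orthogonal pairs of positive lines in $\C^{2,1}$. So after a small periodic change of the $g_j$ these two pairs are equal. Since $T\sigma_{-1}T^{-1}=\sigma_0$, each $\xi_j$ then commutes with $\sigma_0$.

Define $d$ on $\Pi^{-1}(\mathcal Q)$ by formula \eqref{eq:tube}, where now $x$ lies over the part of $\mathcal Q$ with $0\le\operatorname{Re}w\le1$. Here we use a fixed cutoff $\beta$ which is a function of $\Pi(x)$, is $0$ near $\operatorname{Re}w=0$ and $1$ near $\operatorname{Re}w=1$, and is $\sigma_0$-invariant near the semicircle. For small $\varepsilon$ the map $d$ is a local diffeomorphism. Near the preimage of the $j$-th semicircle it satisfies $d\sigma_j=s_jd$. Therefore $d$ extends to a $\rho$-equivariant, $T^{2N}$-invariant local diffeomorphism on $\Pi^{-1}(W\mathcal Q)$.

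This gives a CR-structure on $C_N$ for which $W/W_0$ acts by automorphisms, permuting the four boundary tori transitively. As in the proof of Lemma \ref{lem:tube}, the map $\Phi^{-1}d$ is $C^1$-close to the identity on $\partial\T$. So $d(\partial\T)$ bounds a tubular neighborhood $\nu$ of $\gamma$. The framing given by the orbits of $T_u$ differs from $\ell$ by an integer independent of $N$, which proves (3).
\end{proof}

\subsection{Slabs}
\begin{thm}\label{thm:product}
Let $\mathcal R$ be a finite set of rings of radius $r_0$ containing $\theta_{r_0}$. There is a compact connected oriented surface $\Sigma$ with one boundary circle, and for each $R\in\mathcal R$ a CR-structure $\Sigma(R)$ on $\Sigma\times[0,1]$, such that:
\begin{enumerate}
\item the side $\partial\Sigma\times[0,1]$ develops by $R$, with $\Sigma(R)$ on its inner side;
\item the identity of $\Sigma$ glues the top of any $\Sigma(R)$ to the bottom of any $\Sigma(R')$, compatibly with the CR-structures and with concatenation of rings;
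\item in $\Sigma(\theta_{r_0})$ the side has a collar $\{r_0/2\le|z|\le r_0\}\times[0,1]$ which develops by $\theta$.
\end{enumerate}
\end{thm}

We call $\Sigma(R)$ a \emph{slab}.

\begin{proof}
By Lemma \ref{lem:lower} there is a ring $R_0$ with $R_0\prec\theta_{r_0/2}$ and $R_0\prec R$ for all $R\in\mathcal R$. Let $f:Y\to S^3$ be given by Proposition \ref{prop:branched} for $R_0$.

Near the singular core, $f$ is a 3-fold cyclic branched cover of a solid torus $Q$, followed by an immersion of $Q$. Every knot in a contact manifold is isotopic to a Legendrian one. So after inserting a homeomorphism of $Q$ supported in its interior, we may assume that the branch curve $\gamma\subset Q$ is Legendrian. The class $c$ projects to a longitude $\ell$ of $\gamma$, and $h$ projects to three times the meridian.

Apply Proposition \ref{prop:necklace}, with $N$ so large that $2N+e_0\geq9$, and chosen so that $2N+e_0=3e$ for an integer $e$. Let $E$ be the complement in $Y$ of the preimage of the interior of $\nu$. It is a CR-manifold homeomorphic to the product of a torus and an interval. Let $\widetilde C_N$ be the fiberwise 3-fold cover of $C_N$ to which the copies of $\ell$ lift. We can glue a copy of $E$ to each of its four boundary tori. The result is a CR circle bundle with fiber $h$, whose four boundary tori develop by $\bar R_0$. Its Euler number relative to the curves $c$ is $e\geq3$.

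To three of these tori attach a closed-up shell from $R_0$ to $\theta_{r_0}$. Then attach to each of them a complex Fuchsian bundle from Subsection \ref{sub:bundles}, with the solid torus over $D_{r_0}$ removed. The fiber of such a bundle is $h$, and $c$ bounds a section of the removed solid torus. So it contributes $1-p$ to the Euler number. Take the three genera to be $2$, $2$ and $e-1$. The total Euler number is then zero.

We have obtained a CR-structure on $\Sigma\times\R/\Z$, for some $\Sigma$ with one boundary circle, whose boundary develops by $\bar R_0$. Cut it along $\Sigma\times\{0\}$ and attach a shell from $R_0$ to $R$ along the side. This is $\Sigma(R)$. All shells are standard near their ends, which gives (2). For (3), let the shell to $\theta_{r_0}$ pass through $\theta_{r_0/2}$.
\end{proof}

\section{Immersions using finitely many rings}\label{sec:uniform}

\subsection{Triangulations of bounded degree}
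The \emph{degree} of a triangulation is the largest number of edges at a vertex.

\begin{lem}\label{lem:triangulation}
For every $n$ there is $n'$ such that any triangulation of degree at most $n$ of the boundary of a compact 3-manifold extends to a triangulation of the manifold of degree at most $n'$.
\end{lem}

\begin{proof}
Here bounded means bounded in terms of $n$. Call two bounded-degree triangulations of a closed surface $S$ \emph{neighbors} if, after an isotopy, they have a common subdivision which cuts each triangle into boundedly many pieces. Neighbors are the ends of a bounded-degree triangulation of $S\times[0,1]$: put the common subdivision in the middle level and cone off the cells of the resulting prisms. Stacking any number of these layers at most doubles the degree.

We claim that any two bounded-degree triangulations of $S$ are joined by a sequence of neighbors. Given any triangulation $\tau$, truncate its vertices, so that triangles become hexagons and vertices become polygons. Cone off the hexagons. Triangulate each polygon by a zigzag of diagonals starting at a marked corner. The resulting triangulation $\tau^\sharp$ has universally bounded degree. Moving a mark to the next corner gives a neighbor, since each old diagonal crosses boundedly many new ones and conversely. If $\tau_1$ and $\tau_2$ differ by a Pachner move, and the marks are next to the place of the move, then $\tau_1^\sharp$ and $\tau_2^\sharp$ are neighbors for the same reason. Finally, $\tau$ is a neighbor of $\tau^\sharp$ when $\tau$ has bounded degree. The claim follows from Pachner's theorem \cite{Pa}.

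Now build the manifold from a collar of its boundary by attaching handles. Before attaching a handle, add layers to reach a bounded-degree triangulation of the current surface in which the attaching region has a fixed standard triangulation. Then attach a standard triangulated handle and add a product layer. Each vertex lies in boundedly many layers and handles.
\end{proof}

\subsection{The immersion theorem}
A family of smoothly immersed compact oriented surfaces in $S^3$ has \emph{finite type} if the surfaces can be smoothly triangulated so that only finitely many vertex stars occur, up to isomorphisms commuting with the immersions.

\begin{prop}\label{prop:uniform}
For every family $\mathcal S$ of finite type there is a finite set $\mathcal R$ of rings of radius $r_0$ with the following property.

Let $V$ be a compact connected oriented 3-manifold with a copy of $A$ in its boundary. Let $f$ be an immersion of $\overline{\partial V\setminus A}$ whose components belong to $\mathcal S$. Suppose that:
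\begin{enumerate}
\item near $\partial A$ the map $f$ continues $\theta_{r_0}$, with $V$ on the outer side;
\item the spin structure induced by $f$ extends over $V$.
\end{enumerate}
Then $f$ extends to an immersion of $V$ whose restriction to $A$ is, after rescaling $t$, a concatenation of rings from $\mathcal R$.
\end{prop}

\begin{proof}
Triangulate $\overline{\partial V\setminus A}$ as in the definition of finite type. The two circles of $\partial A$ have boundedly many edges, so we can add a triangulation of $A$ from a finite list. Extend it over $V$ by Lemma \ref{lem:triangulation}, and order the vertices.

Let $V^+$ be obtained by attaching the cell $D_{r_0}\times[0,1]$ along $A$, and let $K$ be the axis of this cell with its product framing. We immerse a collar of $\partial V^+$ by thickening $f$ normally by a fixed small amount, and by using $\theta$ near the two new disks. By (1) and (2), the spin structure on this collar extends over $V^+$. Fix an extension.

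Choose a spanning tree in the dual graph of $V^+$, rooted at the new cell. Thicken the tree to a ribbon, that is, an embedded disk, attached to $K$ along a subarc in the direction of the framing. We take the ribbon to cross each face of the tree in a standard segment, and to have one of finitely many standard shapes in each 3-cell. Slide $K$ across the ribbon. This gives an isotopic framed arc $K'$, framed by the ribbon, which visits every 3-cell and crosses each face of the tree twice. Hence $V$ is identified with the complement in $V^+$ of an open tube around $K'$, and $A$ is identified with the side of this tube.

The cells not contained in $\partial V^+$ give a handle decomposition of $V^+$ relative to the collar. The \emph{type} of a handle consists of the following data on the stars of the vertices of its cell: the ordered combinatorial structure, the map $f$, the oriented ribbon, and the choices made for handles of lower index. We immerse the handles in order of index, making only finitely many choices for each type. Since the degree is bounded, there are finitely many types at each stage, independently of $V$.

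Embed the 0-handles. For each type of 1-handle choose two immersions extending the given ones at its ends, which differ by a full twist. Using one or the other on each 1-handle, we arrange that the induced spin structure is the one fixed above. The immersion then extends formally over each 2-handle, and so it extends by Theorem \ref{thm:h}(1). If the 2-handle is crossed by $K'$, we also require that near each of the two crossings the map is $\theta$ in the coordinates of the tube, with $t$ near $0$. This adds no obstruction, since the crossings are balls disjoint from the attaching region.

Finally consider a 3-handle $B$. As $\pi_2(\mathcal F)=0$, the immersion extends formally over $B$. The tube meets $B$ in a bounded positive number of cylinders. Relative to the ends of a cylinder there are two homotopy classes of formal immersions. They are represented by one period and by two periods of $\theta$. So we may assume that the formal immersion is the differential of $\theta$ on each cylinder, and we cut the cylinders of two periods in the middle.

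Remove the open cylinders from $B$. The remaining manifold is connected and has a nonempty free boundary. Hence it has no 3-handles relative to a neighborhood of its intersection with $\partial B$ and of the middle circles. By Theorem \ref{thm:h}(1) the immersion extends over it, in the given formal class. Each period of the side of the tube is therefore mapped by a ring.

One such extension is chosen for each type of 3-handle. Let $\mathcal R$ be the finite set of rings that occur.
\end{proof}

\section{CR-structures on closed 3-manifolds}\label{sec:proof}
In this section we prove Theorems \ref{thm:main} and \ref{thm:virtual}. All the choices in Subsections \ref{sub:pieces} and \ref{sub:Z} are made before $M$ is given, and their order matters.

\subsection{The boundary pieces}\label{sub:pieces}
Let $S$ be a compact connected oriented surface with one boundary circle and a spin structure. We choose an immersion $\mu:S\to S^3$ which induces this spin structure and agrees near $\partial S$ with the inclusion of $\Delta$. We call it a \emph{membrane}.

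The membranes can be chosen to form a family of finite type. Indeed, cut $S$ along separating circles into a row of two-holed tori and a disk. Every spin structure is bounding on these circles, so we may prescribe the same immersion near each of them as near $\partial S$. For each of the finitely many spin structures on the two kinds of pieces, fix one extension by Theorem \ref{thm:h}(1). The pieces determine the spin structure of $S$, since they are arranged in a row.

Given two membranes $(S,\mu)$ and $(S',\mu')$, join $S$ to $S'$ by the side of $\T_{[0,1]}$. Map these three parts by $\mu$, the inclusion and $T\mu'$. We call this closed immersed surface with corners a \emph{block}. Choose an immersed collar $F$ of each block, on the side that lies in $\T_{[0,1]}$ near the wall of the tube, with smooth inner boundary. Choose a smooth function $\psi$ on the collar which is $0$ on $S$, is $\beta$ on the wall, is $1$ on $S'$, and vanishes near the inner boundary. We make these choices piece by piece from a finite list. Then the inner boundaries form a family of finite type, and there is $\varepsilon>0$ such that for all blocks
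\begin{equation}\label{eq:collar}
x\mapsto\exp\bigl(\psi(x)\xi\bigr)F(x)\quad\text{is an immersion whenever }\|\xi\|\le\varepsilon.
\end{equation}
Fix this $\varepsilon$, and take $L$ from Lemma \ref{lem:tube}.

Next choose $b,b'\in G$ as follows. The tubes $b\T'_{[-1,L]}$ and $b'\T'_{[-L,1]}$ are disjoint. They cross the interior of the annulus $\theta_{r_0}$ transversely in one meridian disk each, at $u<0$ and at $u>0$ respectively. Their parts on the inner side lie in the collar of Theorem \ref{thm:product}(3), and contain $b\T'_{[0,L]}$ and $b'\T'_{[-L,0]}$. Such tubes are obtained from two Legendrian directions transverse to the annulus by applying a sufficiently small dilation.

Concatenate any number of copies of $\theta_{r_0}$. In each copy remove the two meridian disks and attach the walls of the tubes $b\T$ and $b'\T$, from the annulus up to $u=0$. Close them off there by $b\mu$ and $b'\mu'$, where $\mu$ and $\mu'$ are arbitrary membranes. We call the result a \emph{row}. We round its corners in a fixed way by pushing them slightly to its outer side. The rounded rows form a family of finite type.

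Let $\mathcal S$ consist of the rounded rows and the inner boundaries of the collars of blocks. Let $\mathcal R$ be given by Proposition \ref{prop:uniform}, with $\theta_{r_0}$ added. Let $\Sigma$ be given by Theorem \ref{thm:product}.

\subsection{The handlebody $Z$ and the integer $k$}\label{sub:Z}
Choose disjoint arcs $\alpha_1,\dots,\alpha_q$ which cut $\Sigma$ into a disk. For each $i$ take a copy of the slab $\Sigma(\theta_{r_0})$. In it, $\alpha_i\times\{\frac12\}$ is properly isotopic to a Legendrian arc which enters along the axis of $b\T$ and leaves along the axis of $b'\T$, and meets the two chosen tubes nowhere else. By Lemma \ref{lem:tube}(2) this arc has a tubular neighborhood which consists of two short straight pieces at the side of the slab and the tube of an $\varepsilon$-straight sequence
$$g_{i,0},\dots,g_{i,m_i}.$$
Remove this tunnel from the slab. On its wall mark the meridians $c_{i,j}$ at $u=j$, for $0\le j\le m_i$. We define
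$$k=\sum_{i=1}^q(m_i+1).$$

Stack the $q$ drilled slabs, and close up the stack by one more copy of $\Sigma\times[0,1]$. Call the result $Z$. On the last copy we have not yet chosen a CR-structure. Its side is an annulus $A\subset\partial Z$.

Up to isotopy, $Z$ is $\Sigma\times S^1$ with a neighborhood of one copy of each $\alpha_i$ removed. Each annulus $\alpha_i\times S^1$ meets $Z$ in a disk. So $Z$ is obtained by attaching $q$ one-handles to a neighborhood of a circle $K_0=\{x_0\}\times S^1$, where $x_0$ is an interior point away from the arcs.

Let $\mathcal G$ be a rose with one petal for each $c_{i,j}$, so $\pi_1(\mathcal G)=F_k$. Map $\partial Z$ to $\mathcal G$ by sending a collar of $c_{i,j}$ around its petal, in the direction of increasing $u$, and everything else to the vertex.

This map extends over $Z\setminus K_0$. Indeed, $\Sigma\setminus\{x_0\}$ retracts onto the union of $\partial\Sigma$ and the arcs. Map it to $\mathcal G$ so that $\partial\Sigma$ goes to the vertex and $\alpha_i$ runs through the petals of the $i$-th tunnel in order. Then compose with the projection from $Z\setminus K_0$. We obtain
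$$\varphi:\pi_1(Z\setminus K_0)\to F_k.$$
It kills the product longitude of $K_0$. Let $w$ be the image of the meridian.

\subsection{Embedding $Z$ in $M$}
Now let $M$ be a closed oriented 3-manifold with a surjection $\pi_1(M)\to F_k$.

\begin{lem}\label{lem:embed}
There is an orientation-preserving embedding $Z\subset M$ with the following property. The circles $c_{i,j}$ bound disjoint connected two-sided surfaces $S_{i,j}$ in $N=\overline{M\setminus Z}$, and the union of these surfaces does not separate $N$.
\end{lem}

\begin{proof}
Embed a neighborhood of $K_0$ as an unknotted solid torus in a ball, so that the product longitude bounds a disk in the complement. Then $\pi_1(M\setminus K_0)=\pi_1(M)*\Z$. Map this group onto $F_k$ by the given surjection and by sending the meridian to $w$. By surjectivity we can embed the one-handles along disjoint arcs so that the induced homomorphism on $\pi_1(Z\setminus K_0)$ is $\varphi$.

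The group $\pi_1(N)$ surjects onto $\pi_1(M\setminus K_0)$. So the map $\partial Z\to\mathcal G$ extends to a map $N\to\mathcal G$ which is surjective on fundamental groups. Make it transverse to the midpoints of the petals. Their preimages are co-oriented surfaces whose boundary consists of the circles $c_{i,j}$. The dual graph of these surfaces maps to $\mathcal G$, again surjectively on fundamental groups.

Suppose that two components over the same petal face the same complementary region from the same side. Join them by a tube in that region. This reduces the number of components and performs a Stallings fold \cite{St} on the dual graph. When no such pair remains, the map from the dual graph to $\mathcal G$ is locally injective and surjective on fundamental groups. Hence it is an isomorphism. So there is one component over each petal, and one complementary region.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
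Attaching a 2-handle to $N$ along $A$ gives an orientable 3-manifold, which is spin. Restrict one of its spin structures to $N$. For each $S_{i,j}$ let $\mu_{i,j}$ be the membrane inducing the restriction of this spin structure.

Let $N_0$ be the connected manifold obtained by cutting $N$ along all the $S_{i,j}$. For $0\le j<m_i$ it has a boundary component consisting of a copy of $S_{i,j}$, a piece of the tunnel wall and a copy of $S_{i,j+1}$. Map this component as the block with membranes $\mu_{i,j}$ and $\mu_{i,j+1}$. The remaining boundary component contains $A$. Map its part outside $A$ as the row with membranes $\mu_{i,0}$ and $\mu_{i,m_i}$.

These maps induce the chosen spin structure. It suffices to check this on generators of the first homology of $\partial N_0\setminus A$. These are curves in the membranes and a boundary circle of $A$, and on the latter both structures are bounding.

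Remove the collars of the blocks and round the corners of the row. Proposition \ref{prop:uniform} applies to what remains. Putting these pieces back, we obtain an immersion $F:N_0\to S^3$ with the above boundary values, whose restriction to $A$ is a concatenation $R_1\cdots R_n$ of rings from $\mathcal R$. Give the last copy of $\Sigma\times[0,1]$ in $Z$ the structure of the stack $\Sigma(R_1),\dots,\Sigma(R_n)$. By Theorem \ref{thm:product}(2), all of $Z$ is now a CR-manifold.

Write $g_{i,j}^{-1}g_{i,j+1}=\exp(\xi_{i,j})T$. On the collar of the corresponding block replace $F$ by $\exp(\psi\xi_{i,j})F$. By \eqref{eq:collar} the new map, which we still call $F$, is an immersion of $N_0$. On this block, $g_{i,j}F$ restricts to
\begin{itemize}
\item $g_{i,j}\mu_{i,j}$ on the copy of $S_{i,j}$;
\item the tube map \eqref{eq:tube} on the wall;
\item $g_{i,j+1}\mu_{i,j+1}$ on the copy of $S_{i,j+1}$.
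\end{itemize}
Along the row and along $A$, the map $F$ agrees with the charts of $Z$ by construction. In the chart obtained by developing along the $i$-th tunnel, it gives $g_{i,0}\mu_{i,0}$ and $g_{i,m_i}\mu_{i,m_i}$ on the two end membranes.

Thus the charts on the two sides of each $S_{i,j}$ agree up to an element of $G$, and so do the charts of $N_0$ and $Z$ along $\partial Z$. In each case the two pieces lie on opposite sides. Along $c_{i,j}$ three pieces meet. In the chart of the tunnel they are the outside of the tube and the two parts of its inside separated by $g_{i,j}\Delta$, so together they fill a neighborhood exactly once. Hence the structures glue to a CR-structure on $M=Z\cup N$, compatible with the orientation. \qed

\subsection{Proof of Theorem \ref{thm:virtual}}
Finite covers of Euclidean and $Sol^3$-manifolds have the same geometry. By Theorem \ref{thm:goldman} they have no CR-structure.

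Let $M$ be any other closed 3-manifold. After passing to a double cover we may assume that it is oriented. We use the following consequence of geometrization and of the work of Agol \cite{Agol} and others, see \cite{AFW}. Either a finite-index subgroup of $\pi_1(M)$ surjects onto $F_2$, or $M$ has one of the geometries $S^3$, $S^2\times\R$, $\mathbb E^3$, $Nil^3$ and $Sol^3$. All closed hyperbolic 3-manifolds fall in the first case.

In the first case, $F_2$ has a finite-index subgroup that surjects onto $F_k$. So Theorem \ref{thm:main} applies to a finite cover of $M$. In the second case $M$ is finitely covered by $S^3$, by $S^1\times S^2$, or by a compact quotient of the Heisenberg group. Each of these has a CR-structure \cite{BS}. \qed

\end{document}
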